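# Private Density Estimation at Nearly Optimal Cost, via Lipschitz Extensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to logarithmic factors, the sample complexity of learning a mixture of $k$ arbitrary Gaussians in $\mathbb R^d$ to total variation error $\alpha$ under $(\varepsilon,\delta)$-differential privacy:
$$\widetilde\Theta\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\Big).$$
The lower bound was known, while the best upper bound was quadratic in $k$. Our learner is proper and agnostic. The same method gives a nearly optimal private learner for every class of densities of finite pseudo-dimension. It also converts any adversarially robust density estimator into a private one with near-linear overhead.

The method is the one Borgs, Chayes and Smith introduced for private graphon estimation: use a Lipschitz extension as the score of the exponential mechanism. We show that when the output is a set, the extension controls both the sensitivity of the score and the number of candidates, even over an infinite universe.

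## 1. Introduction

Write $\operatorname{ham}(X,Y)$ for the number of positions in which two tuples differ. An algorithm $\mathcal A$ on $\mathcal X^n$ is *$(\varepsilon,\delta)$-private* if $\Pr[\mathcal A(X)\in O]\le e^\varepsilon\Pr[\mathcal A(X')\in O]+\delta$ for all events $O$ whenever $\operatorname{ham}(X,X')\le1$.

In density estimation we are given a class $\mathcal F$ and $n$ independent samples from an unknown distribution $P$. We want an estimate whose total variation distance from $P$ is comparable to
$$\mathrm{OPT}=\inf_{f\in\mathcal F}\mathrm{TV}(P,f).$$
The *realizable* case is $P\in\mathcal F$, and in the *agnostic* case $P$ is arbitrary. Throughout, $0<\varepsilon\le1$ and $0<\alpha,\beta,\delta<1/2$. The letter $C$ denotes a sufficiently large absolute constant.

### 1.1 Previous results

**Gaussian mixtures.** Without privacy, $\widetilde\Theta(kd^2/\alpha^2)$ samples are necessary and sufficient [7]. With privacy, and with no bounds on the parameters, Aden-Ali, Ashtiani and Liaw [1] treated axis-aligned mixtures. Afzali, Ashtiani and Liaw [3] gave the first general bound, of order $k^2d^4$. The best bound to date is due to Ashtiani, Majid and Narayanan [8] and holds in the realizable case:
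$$\widetilde O\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2+k^{1.5}d^{1.75}\log^{0.5}(1/\delta)+k^{1.5}\log^{1.5}(1/\delta)}{\alpha\varepsilon}+\frac{k^2d}{\alpha}\Big).$$
For $k\ge2$, sufficiently small $\alpha,\varepsilon$, and $\delta\le(\alpha\varepsilon/d)^{O(1)}$, they also prove the lower bound
$$\widetilde\Omega\Big(\frac{kd^2}{\alpha^2}+\frac{kd^2}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\Big).\tag{1}$$
They match it for $d=1$ and for $d\ge k^2\log^2(1/\delta)$. The best agnostic bound is $\widetilde O(k^2d^4\log(1/\delta)/(\alpha^2\varepsilon))$ samples, for error $21\,\mathrm{OPT}+\alpha$ [4].

**General classes.** If the *Yatracos sets* $\{x:f(x)>g(x)\}$, for $f,g\in\mathcal F$, have VC dimension $D$, then $O(D/\alpha^2)$ samples suffice without privacy [12]. Private hypothesis selection [11] additionally needs a finite or locally small cover. The robustness-to-privacy reductions [6, 13] work in finite-dimensional parameter spaces.

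Afzali, Ashtiani, Bie, Kamath, Liu, Mouzakis and Singhal [2] recently proved that every learnable class is privately learnable. Their reduction turns an agnostic learner using $m$ samples into a private one using $\widetilde O(m^2\log(1/\delta)/\varepsilon)$ samples. For Yatracos dimension $D$, this gives $\widetilde O(D^2\log(1/\delta)/(\alpha^4\varepsilon))$.

### 1.2 New results

**Theorem 1 (Gaussian mixtures).** *Let $\mathcal F$ be the class of mixtures of $k$ nondegenerate Gaussians in $\mathbb R^d$. Suppose that*
$$n\ge C\Big(\frac{kd^2\log(n/\beta)}{\alpha^2}+\frac{kd^2\log(n/\beta)}{\alpha\varepsilon}+\frac{k\log(1/\delta)}{\alpha\varepsilon}\Big).\tag{2}$$
*There is an $(\varepsilon,\delta)$-private algorithm that, given $n$ samples from any $P$, outputs $\hat f\in\mathcal F$ with $\mathrm{TV}(\hat f,P)\le3\,\mathrm{OPT}+\alpha$ with probability at least $1-\beta$.*

This matches (1) up to logarithmic factors for all $k\ge2$ and all $d$.

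In the next two theorems, densities are taken with respect to a fixed $\sigma$-finite measure $\mu$ on a standard Borel space $\mathcal X$. The *pseudo-dimension* of $\mathcal F$ is the VC dimension of the subgraphs
$$S_f=\{(x,t):0<t<f(x)\}.$$
It is at most the VC dimension of the Yatracos sets. Indeed, if $S_f$ and $S_g$ cut complementary subsets out of a shattered set $\{(x_i,t_i)\}$, then $f(x_i)>g(x_i)$ exactly when $(x_i,t_i)\in S_f$.

**Theorem 2 (finite pseudo-dimension).** *Let $\mathcal F$ have pseudo-dimension at most $D\ge1$, and put $N_0=(D\log(1/\alpha)+\log(1/\beta))/\alpha$. There is an $(\varepsilon,\delta)$-private algorithm that, given*
$$n=O\Big(\frac{D+\log(1/\beta)}{\alpha^2}+\frac{N_0\log(N_0/\delta)}{\varepsilon}\Big)=\widetilde O\Big(\frac D{\alpha^2}+\frac{D\log(1/\delta)}{\alpha\varepsilon}\Big)$$
*samples from any $P$, outputs $\hat f\in\mathcal F$ with $\mathrm{TV}(\hat f,P)\le73\,\mathrm{OPT}+\alpha$ with probability at least $1-\beta$.*

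For example, this covers every $p$-parameter exponential family, with $D=p+1$ and no bound on the parameters.

Call an estimator $A$, mapping $\mathcal X^m$ to densities, *$(\kappa,\alpha)$-robust* for $\mathcal F$ if for every $f\in\mathcal F$, with probability at least $9/10$ over $S\sim f^m$,
$$\mathrm{TV}(A(S'),f)\le\alpha+\kappa\operatorname{ham}(S,S')/m\qquad\text{for all }S'\in\mathcal X^m.\tag{3}$$

**Theorem 3 (robustness implies privacy).** *Suppose that $\mathcal F$ has a $(\kappa,\alpha)$-robust estimator on $m\ge1/\alpha$ samples, where $\kappa\ge1$ is an integer. Put $K=\lceil C\log(\kappa m\log(2/\delta)/(\beta\varepsilon))\rceil$. There is an $(\varepsilon,\delta)$-private algorithm that, given*
$$n=O\Big(\frac{\kappa mK\log(mK/\delta)}{\varepsilon}\Big)=\widetilde O\Big(\frac{\kappa m\log(1/\delta)}\varepsilon\Big)$$
*samples from any $P$, has error $O(\kappa^2(\mathrm{OPT}+\alpha))$ with probability at least $1-\beta$.*

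Section 6 shows that the sample bounds of Theorems 2 and 3 are nearly optimal in the worst case, the latter for constant $\kappa$.

Theorem 3 assumes robustness to adversarial changes of the sample. This asks more than agnostic learnability, so the theorem does not subsume [2]. As in [2, 3, 4, 8], our results concern sample complexity and make no claim about running time.

### 1.3 The idea

Borgs, Chayes and Smith [10] take a score that is well behaved on typical graphs, extend it to a Lipschitz function on all graphs, and use it in the exponential mechanism [16]. Their candidates form a fixed finite set. Ours are finite subsets $H$ of an infinite universe, such as sets of Gaussians or sets of synthetic sample points.

We build the score by McShane's extension formula [15], which is a minimum over reference datasets. The dataset attaining the minimum for $H$ names a short list of items, and adding items to $H$ cannot raise the score unless one of them is on that list. The sets worth considering therefore grow with bounded branching. A logarithmic penalty per item then lets us release a whole set in one step, with no composition over its items.

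The privacy proof (Lemma 5) uses the charging argument of Moran and Yan's structural exponential mechanism [17]. Our contribution to it is the score and the candidate family that make the argument apply. Section 3 also draws on sample compression [7], list decoding into a fixed net [3], and volume counting [8]. Sections 4 and 5 take from [2] the idea of releasing a correlated synthetic sample.

### 1.4 Standard tools

Write $P_X$ for the empirical distribution of $X$. Let $\mathcal T$ be a countable family of sets of VC dimension at most $D\ge1$. Let $X\sim P^n$ and $\gamma\in(0,1/2)$. Each of the following holds with probability at least $1-\beta$ [14].

* **(V1)** If $n\ge C(D+\log(1/\beta))/\gamma^2$, then $|P_X(T)-P(T)|\le\gamma$ for all $T\in\mathcal T$.
* **(V2)** If $n\ge C(D\log(1/\gamma)+\log(1/\beta))/\gamma$, then $|P_X(T)-P(T)|\le P(T)/4+\gamma$ for all $T\in\mathcal T$.

We also use Chernoff's bound: a binomial variable with mean at most $u$ exceeds $2u$ with probability at most $e^{-u/3}$.

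Ties are broken by fixed rules. Minima over datasets involve only projections of Borel sets, so they are universally measurable.

## 2. The mechanism

Fix the following objects, independently of the input:

* a universe $U$;
* a nonempty set $\mathcal G\subseteq\mathcal X^n$ of reference datasets;
* a number $M\ge1$ and, for each $Y\in\mathcal G$, a list $B(Y)\subseteq U$ with $|B(Y)|\le M$;
* an integer-valued function $\varphi(J;X)$ of finite $J\subseteq U$ and $X\in\mathcal X^n$, which is bounded below and changes by at most $1$ when one entry of $X$ changes.

For finite $H\subseteq U$, define
$$s(H;X)=\min_{Y\in\mathcal G}\big\{\operatorname{ham}(X,Y)+\varphi(H\cap B(Y);X)\big\}.\tag{4}$$
The minimum is attained because its terms are integers bounded below. Changing one entry of $X$ changes $s(H;X)$ by at most $2$. When $\varphi$ does not depend on $X$, (4) is McShane's formula applied to the function $Y\mapsto\varphi(H\cap B(Y))$ on $\mathcal G$.

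Call $H$ *essential* for $X$ if $s(H;X)>s(H';X)$ for every proper subset $H'$ of $H$. Let $\mathcal E_X$ be the family of essential sets. It contains $\emptyset$.

**Lemma 4.** *Fix $X$.*

*(a) Every finite $H$ has an essential subset $H'$ with $s(H';X)\ge s(H;X)$.*

*(b) For every finite $H_0$ and $j\ge0$, at most $M^j$ essential sets $H\supseteq H_0$ have $|H\setminus H_0|=j$.*

*Proof.* (a) Take an inclusion-minimal $H'\subseteq H$ with $s(H';X)\ge s(H;X)$.

(b) We use induction on $j$, for all $H_0$ at once. The case $j=0$ is trivial. Let $j\ge1$, and fix $Y_0$ attaining the minimum in $s(H_0;X)$.

If $H\setminus H_0$ misses $B(Y_0)$, then $H\cap B(Y_0)=H_0\cap B(Y_0)$. Taking $Y=Y_0$ in (4) gives $s(H;X)\le s(H_0;X)$, so $H$ is not essential. Hence every set being counted contains $H_0\cup\{u\}$ for some $u\in B(Y_0)\setminus H_0$. There are at most $M$ choices of $u$, and by induction at most $M^{j-1}$ sets for each. ∎

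**The mechanism.** Put $a=\varepsilon/4$ and fix an integer
$$\lambda\ge\frac8\varepsilon\log\frac{10M}\delta,\qquad\text{so that}\qquad Me^{-a\lambda/2}\le\frac\delta{10}\le\frac1{20}.\tag{5}$$
Define
$$w_X(H)=\exp\big(a\,[s(H;X)-\lambda|H|]\big),\qquad Z_X=\sum_{H\in\mathcal E_X}w_X(H).$$
On input $X$, output $H\in\mathcal E_X$ with probability $w_X(H)/Z_X$.

Any one reference dataset bounds $s(\cdot\,;X)$ from above, because its list has finitely many subsets. So $Z_X$ is finite, by (5) and Lemma 4(b) with $H_0=\emptyset$. By Lemma 4(a),
$$Z_X\ge w_X(H^*)\qquad\text{for every finite }H^*\subseteq U,\text{ essential or not}.\tag{6}$$

**Lemma 5.** *The mechanism is $(\varepsilon,\delta)$-private.*

*Proof.* Let $X,X'$ differ in one entry, and put $\theta=\sum_{j\ge1}(Me^{-a\lambda})^j\le\delta/9$. Every $H$ satisfies $w_X(H)\le e^{2a}w_{X'}(H)$.

Let $H\in\mathcal E_X\setminus\mathcal E_{X'}$. Lemma 4(a) gives a proper subset $H'\in\mathcal E_{X'}$ with $s(H';X')\ge s(H;X')\ge s(H;X)-2$. Therefore
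$$w_X(H)\le e^{2a}e^{-a\lambda|H\setminus H'|}\,w_{X'}(H').$$
By Lemma 4(b) for $X$, each $H'$ arises from at most $M^j$ sets $H$ with $|H\setminus H'|=j$. So the total $w_X$-weight of $\mathcal E_X\setminus\mathcal E_{X'}$ is at most $e^{2a}\theta Z_{X'}$. Thus, for every event $O$,
$$Z_X\Pr\nolimits_X[O]\le e^{2a}Z_{X'}\big(\Pr\nolimits_{X'}[O]+\theta\big).$$
Exchanging $X$ and $X'$ and taking $O$ to be the sure event gives $Z_{X'}\le e^{2a}(1+\theta)Z_X$. Hence
$$\Pr\nolimits_X[O]\le e^{\varepsilon}(1+\theta)\big(\Pr\nolimits_{X'}[O]+\theta\big)\le e^\varepsilon\Pr\nolimits_{X'}[O]+3e\theta\le e^\varepsilon\Pr\nolimits_{X'}[O]+\delta.\qquad∎$$

**Lemma 6.** *For every finite $H^*$ and $t\ge0$, with probability at least $1-2e^{-t}$ the output $H$ satisfies*
$$s(H;X)-\lambda|H|/2\ \ge\ s(H^*;X)-\lambda|H^*|-4t/\varepsilon.$$

*Proof.* By (6), a set violating the inequality has probability at most $e^{-t}e^{-a\lambda|H|/2}$. By Lemma 4(b) and (5), these probabilities sum to at most $e^{-t}\sum_{j\ge0}20^{-j}$. ∎

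**Lemma 7 (releasing a stable set).** *Take $\varphi(J;X)=2\lambda|J|$. Suppose that $X^\circ\in\mathcal G$ and $r\ge0$ satisfy*
$$|B(X^\circ)\setminus B(Y)|\le r+\frac{\operatorname{ham}(X^\circ,Y)}{2\lambda}\qquad\text{for all }Y\in\mathcal G.\tag{7}$$
*Let $X$ be any input, let $b=\operatorname{ham}(X,X^\circ)$, and let $t\ge0$. With probability at least $1-2e^{-t}$,*
$$|H\triangle B(X^\circ)|\le4r+4b/\lambda+t.$$

*Proof.* Put $H^*=B(X^\circ)$. By the triangle inequality and (7), every $Y\in\mathcal G$ satisfies
$$\operatorname{ham}(X,Y)+2\lambda|H^*\cap B(Y)|\ge2\lambda|H^*|-2\lambda r-b.$$
Hence $s(H^*;X)-\lambda|H^*|\ge\lambda|H^*|-2\lambda r-b$. For any $H$, taking $Y=X^\circ$ in (4) gives
$$s(H;X)-\lambda|H|\le b+2\lambda|H\cap H^*|-\lambda|H|=b+\lambda|H^*|-\lambda|H\triangle H^*|.$$
Put $j_0=2r+2b/\lambda$. By (6), a set with $|H\triangle H^*|=j\ge2j_0$ has probability at most $e^{a\lambda(j_0-j)}\le e^{-a\lambda j/2}$.

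To count the essential sets at distance $j$ from $H^*$, first choose the $i$ elements of $H^*\setminus H$, in at most $M^i$ ways. Then apply Lemma 4(b) with $H_0=H\cap H^*$. The total is at most $\sum_{i=0}^jM^iM^{j-i}\le(2M)^j$.

By (5), each distance $j\ge2j_0$ therefore has probability at most $10^{-j}$. Sum over $j\ge2j_0+t$. ∎

In Sections 4 and 5, $\mathcal G$ and $B$ depend on auxiliary randomness drawn independently of the data. Lemma 5 applies for each value of that randomness, so privacy is preserved. If $\mathcal G$ is empty, we output $H=\emptyset$.

## 3. Gaussian mixtures: proof of Theorem 1

Put $\gamma=\alpha/16$, $\beta'=\beta/6$ and $L=\lceil k/\gamma\rceil$. By (2), each of $k$, $d$, $1/\gamma$ and $L$ is at most $n$.

Let $U$ be a maximal set of nondegenerate Gaussians with pairwise total variation distance greater than $\gamma$. It is countable, and every nondegenerate Gaussian is within $\gamma$ of a member. Fix $g_0\in U$.

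Let $\mathcal M$ be the countable class of mixtures of at most $k$ members of $U$ whose weights are multiples of $1/L$. For finite $J\subseteq U$, let $\mathcal M(J)$ be the subclass with all components in $J\cup\{g_0\}$. Then
$$|\mathcal M(J)|\le\big((|J|+1)(L+1)\big)^k.\tag{8}$$

### 3.1 Lists of candidate components

Put
$$R=\sqrt{2d\log(2dn/\beta')},\qquad\tau=\big(\beta'3^{-d}n^{-d-1}\big)^2.$$
Call a tuple $(z_0,\dots,z_d)$ of points of $\mathbb R^d$ *regular* if $\|z_i\|\le R$ for all $i$ and
$$|\det(z_1-z_0,\dots,z_d-z_0)|\ge\tau.$$
Say that $\mathcal N(\nu,\Sigma)$ *fits* $(x_0,\dots,x_d)$ if the points $z_i=\Sigma^{-1/2}(x_i-\nu)$ form a regular tuple.

**Lemma 8.** *Let $\xi_1,\dots,\xi_n$ be independent standard Gaussian vectors. With probability at least $1-2\beta'$, every $(d+1)$-tuple of them with distinct indices is regular.*

*Proof.* By a union bound over the $dn$ coordinates, all norms are at most $R$ except with probability $\beta'$.

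For a fixed tuple $(z_0,\dots,z_d)$, the absolute determinant equals $\prod_{i=1}^dh_i$, where $h_i$ is the distance from $z_i$ to the affine hull of $z_0,\dots,z_{i-1}$. Condition on these earlier points and project onto a unit normal of their hull. This gives $h_i\ge|G-c|$ for a standard normal $G$ and a constant $c$. Moreover,
$$\mathbb E|G-c|^{-1/2}\le1+\frac1{\sqrt{2\pi}}\int_{-1}^1|u|^{-1/2}\,du<3.$$
So $\mathbb E|\det|^{-1/2}\le3^d$, and Markov's inequality gives $\Pr[|\det|<\tau]\le3^d\sqrt\tau=\beta'n^{-d-1}$. Take a union bound over tuples. ∎

**Lemma 9.** *At most $(6d^2R/\gamma)^{d^2+d}\,\tau^{-d}$ members of $U$ fit any given tuple $(x_0,\dots,x_d)$.*

*Proof.* We may assume that the matrix $V=(x_1-x_0,\dots,x_d-x_0)$ is invertible, since otherwise no Gaussian fits. For an invertible matrix $W$ and a vector $z$, let $G(W,z)$ be the law of $x_0+VW^{-1}(\xi-z)$, where $\xi\sim\mathcal N(0,I)$.

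Suppose $g=\mathcal N(\nu,\Sigma)$ fits. Then $g=G(W,z)$ with $W=\Sigma^{-1/2}V$ and $z=\Sigma^{-1/2}(x_0-\nu)$. Here $\|z\|\le R$, the columns of $W$ have norm at most $2R$, and $|\det W|\ge\tau$. Put $\rho=\gamma/(2d^2)$ and define the cell
$$\mathcal C_g=\big\{\big((I+E)W,\ (I+E)z+v\big):\ |E_{ij}|\le\rho,\ |v_i|\le\rho\big\}\subseteq\mathbb R^{d^2+d}.$$
Its volume is $(2\rho)^{d^2+d}|\det W|^d\ge(2\rho)^{d^2+d}\tau^d$. Since $\|E\|_{\rm op}\le d\rho\le1/2$, it lies in $[-3R,3R]^{d^2+d}$.

For $(W',z')\in\mathcal C_g$, affine invariance gives
$$\mathrm{TV}\big(G(W',z'),g\big)=\mathrm{TV}\big(\mathcal N(v,(I+E)(I+E)^\top),\ \mathcal N(0,I)\big).$$
The singular values $\sigma_i$ of $I+E$ satisfy $|\sigma_i-1|\le d\rho\le 1/2$. So the Kullback–Leibler divergence between the last two laws is
$$\tfrac12\Big(\|v\|^2+\sum_i(\sigma_i^2-1-2\log\sigma_i)\Big)\le\tfrac12\Big(d\rho^2+3\sum_i(\sigma_i-1)^2\Big)\le2d^3\rho^2.$$
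By Pinsker's inequality, $\mathrm{TV}(G(W',z'),g)\le d^{3/2}\rho\le\gamma/2$. The cells of distinct members of $U$ are therefore disjoint. Comparing volumes bounds their number by $(3R/\rho)^{d^2+d}\tau^{-d}$. ∎

Let $\mathcal G=(\mathbb R^d)^n$. Let $B(Y)$ consist of the members of $U$ that fit some $(d+1)$-tuple of entries of $Y$. By Lemma 9 we may take
$$M=n^{d+1}(6d^2R/\gamma)^{d^2+d}\tau^{-d},\qquad\log M=O\big(d^2\log(n/\beta)\big).\tag{9}$$

### 3.2 A small family of tests

**Lemma 10.** *There is a countable family $\mathcal T$ of VC dimension $O(kd^2\log n)$ such that, for all $f,g\in\mathcal M$, some $T\in\mathcal T$ satisfies $f(T)-g(T)\ge\mathrm{TV}(f,g)-2\gamma$.*

*Proof.* Splitting terms if necessary, write $f=\sum_{i\le k}q_i$ and $g=\sum_{k<i\le2k}q_i$, where each $q_i$ is a positive multiple of a Gaussian density. Let $q=\max_iq_i$ pointwise, and define
$$T_{f,g}=\Big\{x:\ \sum_{i\le k}\Big\lfloor\frac{Lq_i(x)}{q(x)}\Big\rfloor>\sum_{i>k}\Big\lfloor\frac{Lq_i(x)}{q(x)}\Big\rfloor\Big\}.$$
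Let $\mathcal T$ consist of these sets. Rounding lowers each sum by less than $k$. So $|f-g|\le kq/L$ on $T_{f,g}\triangle\{f>g\}$, and
$$\mathrm{TV}(f,g)-\big(f(T_{f,g})-g(T_{f,g})\big)=\int_{T_{f,g}\triangle\{f>g\}}|f-g|\le\frac kL\int(f+g)\le2\gamma.$$

Each $\log q_i$ is a quadratic polynomial. Together these polynomials have $p\le6kd^2$ coefficients. Whether $x\in T_{f,g}$ is determined by the truth values of the inequalities
$$\log q_i(x)-\log q_j(x)\ge\log(l/L),\qquad i,j\in[2k],\ l\in[L].$$
For fixed $x$, these are $4k^2L$ affine inequalities in the coefficients. By Sauer's lemma for halfspaces, $h$ affine inequalities on $\mathbb R^p$ have at most $(h+1)^{p+1}$ truth patterns. A shattered set of size $v$ thus satisfies $2^v\le(4k^2Lv+1)^{p+1}$. Hence $v=O(p\log(pkL))=O(kd^2\log n)$. ∎

### 3.3 The algorithm

Define
$$e_X(f)=\sup_{T\in\mathcal T}|f(T)-P_X(T)|,\qquad\varphi(J;X)=-\min_{f\in\mathcal M(J)}\lceil n\,e_X(f)\rceil.$$
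This $\varphi$ meets the requirements of Section 2, and it is nondecreasing in $J$.

1. Run the mechanism of Section 2 with privacy parameters $(\varepsilon/2,\delta)$ and $\lambda=\lceil(16/\varepsilon)\log(10M/\delta)\rceil$. Call its output $H$.
2. Output $\hat f\in\mathcal M(H)$ with probability proportional to $\exp(-\varepsilon n\,e_X(\hat f)/4)$.

For each $H$, step 2 is the ordinary $(\varepsilon/2,0)$-private exponential mechanism. By Lemma 5 and composition, the algorithm is $(\varepsilon,\delta)$-private.

### 3.4 Accuracy

Round the components and weights of a nearly optimal mixture. This gives $f^*=\sum_{j=1}^k\pi_jg_j\in\mathcal M$, with $g_j=\mathcal N(\nu_j,\Sigma_j)\in U$, such that
$$\eta:=\mathrm{TV}(P,f^*)\le\mathrm{OPT}+3\gamma.$$
Let $H^*=\{g_1,\dots,g_k\}$.

Independently for each $i$, couple $X_i\sim P$ with $X_i^\circ\sim f^*$ so that $\Pr[X_i\ne X_i^\circ]=\eta$. Represent $X_i^\circ=\nu_{c_i}+\Sigma_{c_i}^{1/2}\xi_i$, with a label $c_i\sim\pi$ and an independent $\xi_i\sim\mathcal N(0,I)$.

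For $I\subseteq[k]$, put $u(I)=\Pr[X_i=X_i^\circ,\ c_i\in I]$. Let $f_I$ be $f^*$ with the components indexed by $I$ replaced by $g_0$. Redrawing $X_i^\circ$ from $g_0$ whenever $c_i\in I$ couples $P$ with $f_I$, so
$$\mathrm{TV}(P,f_I)\le\eta+u(I).\tag{10}$$

By (2), the following all hold with probability at least $1-4\beta'$.

* **(i)** $|P_X(T)-P(T)|\le\gamma$ for all $T\in\mathcal T$. This follows from (V1) and Lemma 10.
* **(ii)** For every $I\subseteq[k]$, at least $n(u(I)-\gamma)$ indices $i$ have $X_i=X_i^\circ$ and $c_i\in I$. This follows from Hoeffding's inequality and a union bound over the $2^k$ sets $I$.
* **(iii)** Each $g_j$ fits every $(d+1)$-tuple of points $X_i^\circ$ with distinct indices and label $j$. This is Lemma 8.

Assume (i)–(iii). We claim that
$$s(H^*;X)\ge-n(\eta+2\gamma)-kd-1.\tag{11}$$
Take any $Y$, and let $I=\{j:g_j\notin B(Y)\}$. For $j\in I$, (iii) shows that $Y$ agrees with $X$ at no more than $d$ of the indices with $X_i=X_i^\circ$ and $c_i=j$. By (ii),
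$$\operatorname{ham}(X,Y)\ge n(u(I)-\gamma)-kd.$$
On the other hand, $f_I\in\mathcal M(H^*\cap B(Y))$. By (10) and (i),
$$\varphi(H^*\cap B(Y);X)\ge-n(\eta+u(I)+\gamma)-1.$$
Adding the two bounds cancels $u(I)$ and proves (11).

Taking $Y=X$ in (4) and using monotonicity gives $s(H;X)\le\varphi(H;X)$. By Lemma 6 and (11), with probability at least $1-\beta'$,
$$\min_{f\in\mathcal M(H)}n\,e_X(f)+\frac{\lambda|H|}2\le n(\eta+2\gamma)+kd+1+\lambda k+\frac8\varepsilon\log\frac2{\beta'}\le n(\eta+3\gamma).$$
The last inequality follows from (2), because (9) gives $\lambda k=O\big(k(d^2\log(n/\beta)+\log(1/\delta))/\varepsilon\big)$.

In particular $|H|\le n$, so $\log|\mathcal M(H)|=O(k\log n)$ by (8). With probability at least $1-\beta'$, step 2 adds at most $(4/\varepsilon)\log(|\mathcal M(H)|/\beta')\le\gamma n$ to the minimum of $n\,e_X$. Thus $e_X(\hat f)\le\eta+4\gamma$.

Finally, $e_X(f^*)\le\eta+\gamma$ by (i). Lemma 10 gives
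$$\mathrm{TV}(\hat f,f^*)\le e_X(\hat f)+e_X(f^*)+2\gamma\le2\eta+7\gamma.$$
Hence $\mathrm{TV}(\hat f,P)\le3\eta+7\gamma\le3\,\mathrm{OPT}+\alpha$. The total failure probability is at most $6\beta'=\beta$. ∎

## 4. Finite pseudo-dimension: proof of Theorem 2

Since $L^1(\mu)$ is separable, we may replace $\mathcal F$ by a countable dense subclass $\{f_1,f_2,\dots\}$. This preserves OPT and does not increase the pseudo-dimension.

Put $\gamma=\alpha/264$, and choose $f^*\in\mathcal F$ with $\mathrm{TV}(P,f^*)\le\mathrm{OPT}+\gamma$. Couple $X\sim P^n$ optimally, entry by entry, with $X^\circ\sim(f^*)^n$. By Hoeffding's inequality, except with probability $\beta/5$,
$$b:=\operatorname{ham}(X,X^\circ)\le n(\mathrm{OPT}+2\gamma).\tag{12}$$

**A robust non-private estimator.** We use a standard tournament [9, 12]. For $i<j$, let $T_{ij}=\{f_i>f_j\}$. On a dataset $Y$, whichever $f\in\{f_i,f_j\}$ has the smaller value of $|f(T_{ij})-P_Y(T_{ij})|$ *beats* the other. Put
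$$\ell_Y(f)=\sup\{\mathrm{TV}(f,g):g\text{ beats }f\},$$
with $\sup\emptyset=0$. Let $A(Y)$ be the first $f$ with $\ell_Y(f)<\inf\ell_Y+\gamma$.

The tests involving $f^*$ have the form $\{g>f^*\}$ or $\{g<f^*\}$. Each of these two families has VC dimension at most $D$. Indeed, if one of them shatters points $x_i$, then the subgraphs shatter the points $(x_i,t_i)$, with $t_i$ slightly above $f^*(x_i)$ for the first family and slightly below it for the second.

By (V1), except with probability $\beta/5$, all these tests satisfy $|f^*(T)-P_{X^\circ}(T)|\le\gamma$. For every $Y$ they then satisfy
$$|f^*(T)-P_Y(T)|\le\Delta:=\gamma+\operatorname{ham}(X^\circ,Y)/n.$$
Any $g$ that beats $f^*$ has $\mathrm{TV}(g,f^*)\le2\Delta$, so $\ell_Y(f^*)\le2\Delta$. The estimate $A(Y)$ equals $f^*$, beats it, or is beaten by it. In the last case $\mathrm{TV}(A(Y),f^*)\le\ell_Y(A(Y))\le2\Delta+\gamma$. So in all cases
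$$\mathrm{TV}(A(Y),f^*)\le3\gamma+2\operatorname{ham}(X^\circ,Y)/n\qquad\text{for all }Y.\tag{13}$$

**The private algorithm.** Put
$$N=\big\lceil C(D\log(1/\gamma)+\log(1/\beta))/\gamma\big\rceil,\qquad M=2N,\qquad\lambda=\lfloor n/(8N)\rfloor.$$
The sample size in Theorem 2 ensures (5). It follows that $\lambda\ge8$, and so $\lambda\ge n/(9N)$.

Independently of the data, draw a Poisson point process $U$ on $\mathcal X\times(0,\infty)$ with intensity $N\cdot\mu\otimes\mathrm{Leb}$. Put $U_f=U\cap S_f$, and define
$$\mathcal G=\{Y:|U_{A(Y)}|\le M\},\qquad B(Y)=U_{A(Y)}.$$
Run the mechanism with $\varphi(J;X)=2\lambda|J|$ to obtain $H$. Output the first $\hat f\in\mathcal F$ that minimizes $|H\setminus S_{\hat f}|$. This is private by Lemma 5 and post-processing.

**Accuracy.** Condition on $X$ and $X^\circ$. Put $f^\circ=A(X^\circ)$ and $H^*=U_{f^\circ}$. The size of $H^*$ is Poisson with mean $N$, so it lies in $[3N/4,5N/4]$ except with probability $\beta/5$. In that case $X^\circ\in\mathcal G$.

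Given their number, the points of $H^*$ are independent and uniform on $S_{f^\circ}$. Such a point lies outside $S_f$ with probability $\int(f^\circ-f)_+\,d\mu=\mathrm{TV}(f^\circ,f)$. By (V2), except with probability $\beta/5$, every $f\in\mathcal F$ satisfies
$$\tfrac12\mathrm{TV}(f^\circ,f)-\gamma\ \le\ \frac{|H^*\setminus S_f|}N\ \le\ 2\,\mathrm{TV}(f^\circ,f)+2\gamma.\tag{14}$$

By (13), $\mathrm{TV}(f^\circ,A(Y))\le6\gamma+2\operatorname{ham}(X^\circ,Y)/n$. So for $Y\in\mathcal G$,
$$|H^*\setminus B(Y)|\le14\gamma N+4N\operatorname{ham}(X^\circ,Y)/n.$$
This gives (7) with $r=14\gamma N$. Apply Lemma 7 with $t=\gamma N$. Except with probability $\beta/5$,
$$|H\triangle H^*|\le57\gamma N+36Nb/n.$$

By the choice of $\hat f$, we have $|H\setminus S_{\hat f}|\le|H\setminus S_{f^\circ}|=|H\setminus H^*|$. Therefore
$$|H^*\setminus S_{\hat f}|\le|H^*\setminus H|+|H\setminus S_{\hat f}|\le|H\triangle H^*|.$$
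The lower bound in (14) now gives $\mathrm{TV}(f^\circ,\hat f)\le116\gamma+72b/n$. Combining this with (12), (13) and the choice of $f^*$,
$$\mathrm{TV}(\hat f,P)\le116\gamma+72(\mathrm{OPT}+2\gamma)+3\gamma+(\mathrm{OPT}+\gamma)=73\,\mathrm{OPT}+\alpha.\qquad∎$$

## 5. Robustness implies privacy: proof of Theorem 3

For an arbitrary class we have no uniform bound like (14). Instead, as in [10], we restrict to a set of well-behaved datasets that contains typical samples, and extend the score from there. We need two tools.

**Correlated sampling** [5; see also 2]. There is a joint construction of random points $Z_q\sim q$, one for each $\mu$-density $q$, such that $\Pr[Z_q\ne Z_{q'}]\le2\,\mathrm{TV}(q,q')$ for all $q,q'$.

**Medians.** Given points $y_1,\dots,y_p$ of a metric space, their *median* is the $y_i$ that minimizes the radius of a closed ball around it containing more than $p/2$ of the points.

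**Lemma 11.** *Let $y^*$ be a point and let $\zeta>0$. Suppose that $\sum_{i\in I}\operatorname{dist}(y_i,y^*)\le\zeta p$ for some set $I$ of at least $3p/4$ indices. Then the median is within $15\zeta$ of $y^*$.*

*Proof.* At least $3p/4-p/5>p/2$ of the points lie within $5\zeta$ of $y^*$. So the median's ball has radius at most $10\zeta$, and it contains one of these points. ∎

**The algorithm.** Put
$$N=M=mK,\qquad\lambda=\lceil(8/\varepsilon)\log(10N/\delta)\rceil,\qquad p=240\kappa\lambda K,\qquad n=pm=240\kappa\lambda N.$$
Draw $N$ independent copies of the correlated sampling construction, independently of the data. They assign to each density $q$ a vector $z(q)\sim q^N$.

Split a dataset $Y$ into $p$ blocks $Y_1,\dots,Y_p$ of size $m$. Let $v(Y)\in\mathcal X^N$ be the median of $z(A(Y_1)),\dots,z(A(Y_p))$ in Hamming distance. Set
$$U=[N]\times\mathcal X,\qquad B(Y)=\{(l,v(Y)_l):l\in[N]\}.$$
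Fix $x_0\in\mathcal X$, and write $Y^I$ for $Y$ with the entries indexed by $I$ replaced by $x_0$. Let $\mathcal G$ consist of the datasets $Y$ such that
$$\operatorname{ham}\big(v(Y),v(Y^I)\big)\le120\alpha N+60\kappa N|I|/n\qquad\text{for all }I\subseteq[n].\tag{15}$$

Run the mechanism with $\varphi(J;X)=2\lambda|J|$ to obtain $H$. Define $y\in\mathcal X^N$ as follows: $y_l=x$ if $(l,x)$ is the only element of $H$ with first coordinate $l$, and $y_l=x_0$ otherwise. Split $y$ into $K$ blocks of size $m$ and apply $A$ to each. Output the median $\hat f$ of the results in total variation distance. This is private by Lemma 5 and post-processing.

**Every reference dataset satisfies (7).** Let $X^\circ,Y\in\mathcal G$, and let $I$ be the set of positions where they differ. Then $(X^\circ)^I=Y^I$. Two applications of (15) give
$$|B(X^\circ)\setminus B(Y)|=\operatorname{ham}\big(v(X^\circ),v(Y)\big)\le240\alpha N+\frac{120\kappa N|I|}n=240\alpha N+\frac{\operatorname{ham}(X^\circ,Y)}{2\lambda}.$$
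This is (7) with $r=240\alpha N$.

**A clean sample lies in $\mathcal G$.** Choose $f\in\mathcal F$ with $\mathrm{TV}(P,f)\le\mathrm{OPT}+\alpha$. Couple $X$ optimally, entry by entry, with $X^\circ\sim f^n$. Put $z^*=z(f)$. Call a block $S$ of $m$ points *good* if it satisfies (3). Each of the following fails with probability at most $\beta/5$.

* **(i)** $b:=\operatorname{ham}(X,X^\circ)\le2n(\mathrm{OPT}+\alpha)$.
* **(ii)** At least $3p/4$ blocks of $X^\circ$ are good.
* **(iii)** At least $3K/4$ blocks of $z^*$ are good.
* **(iv)** For every good block $S$ of $X^\circ$ and every $J\subseteq[m]$,
$$\operatorname{ham}\big(z(A(S^J)),z^*\big)\le4N(\alpha+\kappa|J|/m).$$

Statement (i) follows from Chernoff's bound, since $\alpha n\ge\alpha N\ge K$. Statements (ii) and (iii) follow from Hoeffding's inequality.

For (iv), condition on $X^\circ$, and fix $S$ and $J$ with $|J|=j$. The distance in question is binomial, with mean at most $2N(\alpha+\kappa j/m)$. This bound on the mean is at least $2K(1+j)$. By Chernoff's bound and a union bound, (iv) fails with probability at most
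$$p\sum_{j\ge0}m^je^{-2K(1+j)/3}\le2pe^{-2K/3}\le\beta/5.$$
Here we used the choice of $K$ and the estimate $p=O(\kappa mK^2\log(2/\delta)/\varepsilon)$.

Assume (i)–(iv), and fix $I\subseteq[n]$. Sum (iv) over the good blocks, taking $J$ to be the part of $I$ in each block. Lemma 11 then gives
$$\operatorname{ham}\big(v((X^\circ)^I),z^*\big)\le60N(\alpha+\kappa|I|/n).\tag{16}$$
Together with the case $I=\emptyset$, this shows that $X^\circ$ satisfies (15). So $X^\circ\in\mathcal G$.

**Accuracy.** Apply Lemma 7 with $t=K\le\alpha N$. Except with probability $\beta/5$,
$$\operatorname{ham}(y,v(X^\circ))\le|H\triangle B(X^\circ)|\le961\alpha N+960\kappa Nb/n.$$
By (16) with $I=\emptyset$, it follows that $\operatorname{ham}(y,z^*)\le1021N(\alpha+\kappa b/n)$.

Now apply (3) to the good blocks of $z^*$, and then Lemma 11. Using (i), we obtain
$$\mathrm{TV}(\hat f,f)\le15\big(\alpha+\kappa\operatorname{ham}(y,z^*)/N\big)=O\big(\kappa^2(\mathrm{OPT}+\alpha)\big).$$
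Adding $\mathrm{TV}(f,P)\le\mathrm{OPT}+\alpha$ completes the proof. ∎

## 6. Optimality of Theorems 2 and 3

Let $\mathcal F_D$ be the class of distributions on a countably infinite set that have at most $D$ atoms. Its pseudo-dimension is at most $D$. The following is a standard group-privacy argument.

**Proposition 12.** *Let $D\ge2$ and $\alpha\le1/16$. Any $(\varepsilon,\delta)$-private algorithm that learns $\mathcal F_D$ to error $\alpha$ with probability $2/3$ needs*
$$n\ge\frac{D-1}{32\alpha\varepsilon}\log\Big(1+\frac\varepsilon{4\delta}\Big).$$

*Proof.* Put $k=D-1$, and draw $z_1,\dots,z_k$ independently and uniformly from $[R]$, for a large integer $R$. Let $P$ give mass $8\alpha/k$ to each point $(i,z_i)$ and the remaining mass to a point $0$.

Let $E_i$ be the event that the output gives $(i,z_i)$ mass at least $4\alpha/k$. Error at most $\alpha$ forces $E_i$ for at least $3k/4$ indices. So $\Pr[E_i]\ge1/2$ for some $i$.

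By Markov's inequality, with probability at least $3/4$ the sample has at most $c=32\alpha n/k$ copies of $(i,z_i)$. Replacing all copies by $0$ gives a dataset independent of $z_i$. On that dataset, $E_i$ has probability at most $k/(4\alpha R)$. Group privacy yields
$$\frac12\le\frac14+e^{\varepsilon c}\frac{k}{4\alpha R}+\delta\,\frac{e^{\varepsilon c}-1}{\varepsilon}.$$
Let $R\to\infty$ and rearrange. ∎

Learning $\mathcal F_D$ also needs $\Omega(D/\alpha^2)$ samples without privacy. So for $\delta\le\varepsilon^2$, both terms in Theorem 2 are necessary up to logarithmic factors.

The empirical distribution is $(1,\alpha)$-robust for $\mathcal F_D$ with $m=O(D/\alpha^2)$. Taking $\alpha$ to be a small constant shows that the factor $\log(1/\delta)/\varepsilon$ in Theorem 3 is necessary as well.

It remains open whether near-linear overhead is possible assuming only agnostic learnability.
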